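\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\HH}{\mathcal H}
\newcommand{\ol}{\overline}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\one}{{\bf 1}}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\sgn}{sgn}

\title{Contractive projections on complex Banach lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every contractive projection on a separable complex Banach function space is, apart from a degenerate part, an orthogonal sum of weighted conditional expectations. No smoothness, convexity or symmetry is required of the norm. This has two consequences. First, every separable 1-complemented subspace of an order continuous complex Banach lattice is isometric to a Banach lattice; the atomic case is the 1976 theorem of Kalton and Wood. Second, we characterize the strictly monotone function spaces in which the Douglas--And\^o theorem holds, and we verify the condition for Orlicz spaces and for $L^p(L^q)$.
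\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}

A subspace of a Banach space is \emph{1-complemented} if it is the range of a \emph{contractive projection}, that is, of an idempotent operator of norm one. A basic problem of isometric Banach space theory is to decide which structures pass to such subspaces. This paper concerns the structure of a Banach lattice.

The model is the theorem of R.~G.~Douglas \cite{Do} and T.~And\^o \cite{An}, completed by L.~Tzafriri \cite{Tz}. For $1\le p<\infty$, $p\ne2$, a contractive projection on $L^p$ acts as a weighted conditional expectation on the support of its range, and the range is isometric to an $L^p$-space. In 1976, N.~J.~Kalton and G.~V.~Wood \cite{KW} found a result that needs no formula for the norm: a 1-complemented subspace of a complex space with a 1-unconditional basis again has a 1-unconditional basis. Y.~Benyamini, P.~Flinn and D.~R.~Lewis \cite{BFL} showed that this is false for real scalars.

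The spaces with a 1-unconditional basis are the \emph{atomic} separable order continuous Banach lattices. This leaves the continuous case:

\smallskip
\emph{Is a 1-complemented subspace of a separable complex Banach function space isometric to a Banach lattice? What form does the projection take?}
\smallskip

The first question is the isometric form of the complemented subspace problem for these lattices, and the second is the problem of extending the Douglas--And\^o theorem beyond $L^p$. We refer to the surveys \cite{HT} and \cite{Ran} for their history. For unrestricted lattices the first answer is negative. Building on \cite{PS}, D.~de~Hevia, G.~Mart\'inez-Cervantes, A.~Salguero-Alarc\'on and P.~Tradacete \cite{HMST} found a 1-complemented subspace of a nonseparable complex $C(K)$-space that is not even isomorphic to a Banach lattice.

The positive results known to us restrict either the projection or the norm. P.~G.~Dodds, C.~B.~Huijsmans and B.~de~Pagter \cite{DHP} treated positive projections. Y.~Raynaud \cite{Ray} described the contractive projections on Hilbert-valued $L^p$-spaces. B.~Lemmens, B.~Randrianantoanina and O.~van~Gaans \cite{LRG} did so for $\ell^p(\ell^q)$ with $p,q\in(1,\infty)\setminus\{2\}$. To our knowledge, the questions above were open for reflexive lattices, and even for nonatomic Orlicz spaces and for $L^p(L^q)$.

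\subsection{Main Results}

We answer both questions. Scalars are complex throughout.

\begin{definition}\label{def}
A \emph{function space} is a separable Banach space $X$ of measurable functions on a complete probability space $(\Omega,\Sigma,\mu)$, such that
\begin{enumerate}
\item if $h\in X$, $f$ is measurable and $|f|\le|h|$, then $f\in X$ and $\|f\|\le\|h\|$;
\item some $x\in X$ has \emph{full support}, that is, $x\neq 0$ almost everywhere.
\end{enumerate}
The dual $X^*$ is then a space of functions under the bilinear pairing $\int fh\,d\mu$. For a contractive projection $P$ on $X$ we write
$$M=\Ran P,\qquad N=\Ran P^*,\qquad \Sigma_P=\{A\in\Sigma:\chi_AP=P\chi_A\}.$$
We call $P$ \emph{nondegenerate} if the supports of $M$ and of $N$ are both equal to $\Omega$.
\end{definition}

A $\sigma$-finite measure can be replaced by an equivalent probability measure, so it is covered too. Every contractive projection becomes nondegenerate when compressed to the intersection of the two supports, and its range is unchanged up to isometry (Lemma \ref{nondeg}).

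\begin{theorem}\label{main}
Let $P$ be a nondegenerate contractive projection on a function space $X$. There are a measurable function $w>0$ and a finite or infinite sequence $(u_n)$ in $M$, with $w\ol{u_n}\in N$, for which the following holds. Put $\la f,h\ra=\E(f\ol hw\,|\,\Sigma_P)$.
\begin{enumerate}
\item We have $\la u_n,u_m\ra=0$ for $n\ne m$, and
$$Pf=\sum_n\frac{\la f,u_n\ra}{\la u_n,u_n\ra}\,u_n,\qquad f\in X,$$
with convergence in $X$.
\item If $x,y\in M\cap L^2(w\,d\mu)$ and $\la y,y\ra\le\la x,x\ra$, then $\|y\|\le\|x\|$.
\item $M$ is isometric to an order continuous Banach lattice.
\end{enumerate}
\end{theorem}

Sums of this kind occur in \cite{Ray} for Hilbert-valued $L^p$-spaces. The theorem shows that no lattice norm admits anything else. For abstract lattices it gives the following.

\begin{corollary}\label{lattice}
Let $M$ be a separable 1-complemented subspace of a complex Banach lattice $X$. If $X$ is order continuous, or if $M$ contains no isomorphic copy of $c_0$, then $M$ is isometric to an order continuous Banach lattice.
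\end{corollary}

The conclusion can fail when neither hypothesis holds; see the example at the end of Section 4.

Recall that $M$ has \emph{local unconditional constant one}, in the sense of Gordon and Lewis, if for every $\varepsilon>0$ the inclusion of each finite-dimensional subspace into $M$ factors through a space with a 1-unconditional basis, with product of norms at most $1+\varepsilon$.

\begin{corollary}\label{lust}
A separable reflexive complex Banach space is isometric to a Banach lattice if and only if it has local unconditional constant one.
\end{corollary}

Next we determine when the sum in Theorem \ref{main} reduces to one term. A \emph{weighted conditional expectation} is an operator
$$f\mapsto \frac{\E(f\ol uw\,|\,\Sigma')}{\E(|u|^2w\,|\,\Sigma')}\,u,$$
where $\Sigma'\subseteq\Sigma$ is a $\sigma$-algebra, $u\in X$, $w>0$ and $w\ol u\in X^*$. We say that $X$ has the \emph{Douglas--And\^o property} if every contractive projection restricts to a weighted conditional expectation on $\chi_SX$, where $S$ is the support of its range. The space $X$ is \emph{strictly monotone} if $|f|\le|h|$ and $\|f\|=\|h\|$ imply $|f|=|h|$.

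\begin{theorem}\label{DA}
A strictly monotone function space has the Douglas--And\^o property if and only if each of its 1-complemented subspaces isometric to the Euclidean space $\C^2$ is spanned by two disjointly supported functions.
\end{theorem}

\begin{corollary}\label{examples}
Let $I=(0,1)$ or $I=(0,\infty)$.
\begin{enumerate}
\item If $1\le p,q<\infty$ and $p,q\ne2$, then $L^p(I;L^q(I))$ has the Douglas--And\^o property.
\item Let $\Phi:[0,\infty)\to[0,\infty)$ be convex, zero exactly at $0$, and $C^1$ on $(0,\infty)$, with $\sup_{t>0}\Phi(2t)/\Phi(t)<\infty$. If there is no interval $[0,r]$, $r>0$, on which $\Phi$ is a multiple of $t^2$, then $L^\Phi(I)$ with the Luxemburg norm has the Douglas--And\^o property. For $I=(0,\infty)$ the converse also holds.
\end{enumerate}
\end{corollary}

All of these results rest on the next theorem. It says that a single norming functional supplies a Hilbert space structure in which $P$ is symmetric.

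\begin{theorem}\label{sym}
Let $P$ be a nondegenerate contractive projection on a function space. Suppose that $x\in M$ has full support and has a unique norming functional of norm one in $N$. Write this functional as $v\ol x$. Then $v\geq 0$ and
$$P^*(v\ol f)=v\,\ol{Pf},\qquad f\in xL^\infty .$$
\end{theorem}

The strategy comes from the extension theorem of X.~Fu, K.~Guo and D.~Li \cite[Theorem 1.6]{FGL} for subspaces of $L^p$. They arrange that $P\one=\one$, fix one $g\in M$, and use the norming functionals of all the functions $\lambda-g$, $\lambda\in\C$, at once. This gives an identity over the $\sigma$-algebra of $g$, which they then extend to the $\sigma$-algebra of $M$.

In $L^p$ the norming functionals are explicit, and \cite{FGL} solves the resulting convolution equation by the Fourier transform. In a general lattice only their arguments are known. We eliminate the unknown moduli with a commutator identity for Hermitian operators, which were also the tool of \cite{KW}. The rank-one Hermitian operators used there are unavailable without atoms. Instead we localize the identity at a pair of points, and we use the fact that $\lambda-g$ takes every relative phase at those two points as $\lambda$ varies.

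Section 2 contains preliminaries. Theorem \ref{sym} is proved in Section 3. Theorem \ref{main} is proved in three steps in Section 4, together with Corollaries \ref{lattice} and \ref{lust}. Section 5 treats the Douglas--And\^o property.

\medskip
\noindent{\bf Notation.} Relations between functions or sets hold up to null sets, and $0/0=0$. A bounded function also denotes the operator of multiplication by it. We write $L^\infty_\R$ for the real functions in $L^\infty=L^\infty(\mu)$, and $\Sigma(\mathcal G)$ for the complete $\sigma$-algebra generated by a family $\mathcal G$ of functions. Integrals are taken with respect to $\mu$ unless stated otherwise.

\section{Preliminaries}

\subsection{Function Spaces}

We use the following standard facts; see \cite[Sections 1.a and 1.b]{LT}. In a function space, norm convergence implies convergence in measure. Since the space is separable, its norm is order continuous: a dominated sequence that converges almost everywhere converges in norm. Hence $xL^\infty$ is dense in $X$ when $x$ has full support, $\Sigma_P$ is a $\sigma$-algebra, and $P$ commutes with $L^\infty(\Sigma_P)$. Conversely, every separable order continuous Banach lattice is lattice isometric to a function space \cite[Theorem 1.b.14]{LT}.

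\begin{lemma}\label{nondeg}
Let $P$ be a contractive projection on a function space $X$, and let $\chi$ be the indicator of the intersection of the supports of $M$ and $N$. Then $\chi P\chi$ is a nondegenerate contractive projection on $\chi X$. Its range is $\chi M$, and $\|\chi x\|=\|x\|$ for $x\in M$.
\end{lemma}

\begin{proof}
Let $S$ and $S'$ be the supports of $M$ and $N$. Then $P=\chi_SP=P\chi_{S'}$, so $P\chi P=P$. Thus $\chi P\chi$ is a projection onto $\chi M$, and its adjoint has range $\chi N$. For $x\in M$ we have $\|x\|=\|P\chi x\|\le\|\chi x\|\le\|x\|$.
\end{proof}

We also need a well-known fact about completions.

\begin{lemma}\label{completion}
Let $L$ be a vector lattice with a lattice seminorm for which every increasing order bounded sequence is Cauchy. Then its Hausdorff completion is an order continuous Banach lattice.
\end{lemma}

\begin{proof}
Let $0=y_0\le y_1\le\dots\le y$ in the completion. Choose $d_k,y'\in L_+$ within $\varepsilon2^{-k}$ of $y_k-y_{k-1}$ and within $\varepsilon$ of $y$, respectively. The sequence $(d_1+\dots+d_n)\wedge y'$ is Cauchy and stays within $2\varepsilon$ of $y_n$. So $(y_n)$ converges, and this property characterizes order continuity \cite[Proposition 1.a.8]{LT}.
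\end{proof}

From here through the proof of Theorem \ref{main}, $P$ is a nondegenerate contractive projection on a function space $X$. If $B\in\Sigma_P$ is not null, then the restriction of $P$ to $\chi_BX$ is again nondegenerate.

\subsection{Hermitian Operators}

Restriction of functionals identifies $N$ isometrically with $M^*$. A pair $(x,x^*)\in M\times N$ is \emph{norming} if $\int xx^*=\|x\|\|x^*\|$. Since $\int|xx^*|\le\|x\|\|x^*\|$, every norming pair satisfies
\begin{equation}\label{phase}
xx^*\ge0 .
\end{equation}
A bounded operator $T$ on $M$ is \emph{Hermitian} if $\int (Tx)x^*$ is real for all norming pairs. We use two classical facts \cite[Sections 4, 5 and 9]{BD}:
\begin{enumerate}
\item[(H1)] If $S$ and $T$ are Hermitian, then so is $i[S,T]=i(ST-TS)$.
\item[(H2)] If $T$ and $iT$ are Hermitian, then $T=0$.
\end{enumerate}
For $f\in L^\infty_\R$, define $T_f$ on $M$ by $T_fx=P(fx)$. It is Hermitian by \eqref{phase}, because $\int(T_fx)x^*=\int fxx^*$.

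Let $x\in M$ have full support. A \emph{norming weight} for $x$ is a function $v$ such that $v\ol x\in N$ has norm one and $(x,v\ol x)$ is norming. Such weights exist by the Hahn--Banach theorem, and they are nonnegative by \eqref{phase}. By (H1) applied to $T_f$ and $T_h$, they satisfy
\begin{equation}\label{adm}
\re\int fv\ol x\,P(hx)=\re\int hv\ol x\,P(fx),\qquad f,h\in L^\infty_\R .
\end{equation}
We call any $v\ge0$ with $v\ol x\in N$ that satisfies \eqref{adm} an \emph{admissible weight} for $x$.

\begin{lemma}\label{zero}
Let $x\in M$ have full support.
\begin{enumerate}
\item If $v$ is a norming weight for $x$, then $\{v=0\}\in\Sigma_P$.
\item There is a strictly positive admissible weight for $x$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Put $x^*=v\ol x$ and $A=\{v=0\}$. For a complex function $\theta$ with $|\theta|\le\chi_A$, let $y_\theta=P(\chi_{\Omega\setminus A}x+\theta x)$. Then $\|y_\theta\|\le\|x\|$ and $\int y_\theta x^*=\|x\|$, so $(y_\theta,x^*)$ is norming. By \eqref{phase}, the function $x^*P(\theta x)=x^*(y_\theta-y_0)$ is real. The same holds with $i\theta$ in place of $\theta$, so $x^*P(\theta x)=0$. By density, $P$ leaves $\chi_AX$ invariant.

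It follows that $e=T_{\chi_A}$ is a Hermitian projection of $M$ onto $M\cap\chi_AX$, and that every $T_f$ leaves the range of $e$ invariant. Hence $D=[e,T_f]$ equals $eT_f(1-e)$, and $[e,D]=D$. By (H1), both $iD$ and $i[e,iD]=-D$ are Hermitian. By (H2), $e$ commutes with every $T_f$.

Let $y\in\ker e$, and let $f\in L^\infty_\R$ be supported in $A$. Then $T_fy=eT_fy=T_fey=0$, so $\int fyy^*=0$ for all $y^*\in N$. As $N$ has support $\Omega$, the function $y$ vanishes on $A$. Thus $e$ is multiplication by $\chi_A$ on $M$. Now for every $f\in L^\infty_\R$,
$$P(\chi_Afx)=T_fex=eT_fx=\chi_AP(fx).$$
By linearity and density, $A\in\Sigma_P$.

(2) Let $B\in\Sigma_P$ be non-null. Take a norming weight for $\chi_Bx$ in the space $\chi_BX$ and extend it by zero. It is an admissible weight for $x$, and by (1) its support is a non-null subset of $B$ that belongs to $\Sigma_P$. A maximal family $(v_n)$ of such weights with disjoint supports is countable, and its supports cover $\Omega$. The weight $\sum2^{-n}v_n$ is as required.
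\end{proof}

\subsection{A Limit Lemma}

We call $x\in M$ \emph{regular} if it has full support and exactly one norming weight.

\begin{lemma}\label{residual}
The regular elements form a residual subset of $M$.
\end{lemma}

\begin{proof}
By Mazur's theorem, the smooth points of the separable space $M$ form a residual set. For $x,y\in M$, the support of $x+\lambda y$ is the union of the supports of $x$ and $y$ for all but countably many $\lambda$. Since $M$ has support $\Omega$, each set $\{x\in M:\mu(x=0)<1/n\}$ is therefore dense. It is open because norm convergence implies convergence in measure.
\end{proof}

\begin{lemma}\label{limit}
Let $x_n\to x$ in $M$, where all these functions have full support, and let $v_n$ be a norming weight for $x_n$. Then there are $v_j'\in{\rm conv}\{v_n:n\ge j\}$ that converge almost everywhere to a norming weight for $x$.
\end{lemma}

\begin{proof}
Pass to a subsequence such that $x_n\to x$ almost everywhere and $v_n\ol{x_n}$ converges weak$^*$. The limit is $v\ol x$ for a norming weight $v$ of $x$. By Egorov's theorem there are sets $K_j\uparrow\Omega$ on each of which $|x|$ is bounded away from zero and $x_n\to x$ uniformly. Since $L^\infty(K_j)\subseteq X$, we have $v_n\ol{x_n}\to v\ol x$ weakly in $L^1(K_j)$. Hence a tail of $(v_n)$ converges to $v$ weakly in $L^1(K_j)$. Choose $v'_j\in{\rm conv}\{v_n:n\ge j\}$ with $\int_{K_j}|v'_j-v|\le2^{-j}$.
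\end{proof}

\section{The Symmetry Theorem}

In this section we prove Theorem \ref{sym}. The first subsection reduces it to a statement about a single function $g\in M$, and the second proves that statement.

\subsection{Reduction to a Single Function}

Let $x$ be regular with norming weight $v$. We may assume $\|x\|=1$. By Lemma \ref{zero}, the set $S=\{v>0\}$ belongs to $\Sigma_P$, so it suffices to prove the theorem on $\chi_SX$. There $\chi_Sx$ is still regular: its norm is one, so each of its norming functionals in $\chi_SN$ also norms $x$.

The map $f\mapsto f/x$ carries $\chi_SX$ isometrically onto a function space over the probability measure $|x|^2v\,d\mu$. After this change of density we are in the following situation, which we assume for the rest of the section:
\begin{center}
$\one\in M$ is regular, $\|\one\|=1$, and the norming weight of $\one$ is $\one$.
\end{center}
In particular $L^\infty\subseteq X\subseteq L^1$. Define complex bilinear forms on $L^\infty$ by
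$$\beta(f,h)=\int f\,Ph,\qquad C(f,h)=\frac1i\Big(\beta(f,h)-\ol{\beta(\ol h,\ol f)}\Big).$$
Both are bounded, and both are separately continuous under bounded almost everywhere convergence. Theorem \ref{sym} is the assertion that $C=0$.

By \eqref{adm} with $x=v=\one$, the form $C$ is real on real functions. Together with $P\one=P^*\one=\one$, this gives
\begin{equation}\label{Creal}
\ol{C(f,h)}=C(\ol f,\ol h),\qquad C(f,\one)=0 .
\end{equation}

Fix a countable dense set $\Lambda\subseteq\C\setminus\{0\}$ with no four points on a circle or a line. We call $g\in M$ \emph{generic} if $\one-\lambda g$ is regular for every $\lambda\in\Lambda$. By Lemma \ref{residual} and Baire's theorem, generic functions are dense in $M$.

\begin{lemma}\label{local}
If $g$ is generic and $B\in\Sigma(g)$, then
\begin{equation}\label{module}
C(\chi_Bf,h)=C(f,\chi_Bh),\qquad f,h\in L^\infty .
\end{equation}
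\end{lemma}

We first show how the theorem follows.

\begin{proof}[Proof of Theorem \ref{sym}]
The sets $B$ that satisfy \eqref{module} form a $\sigma$-algebra. Since generic functions are dense, it contains $\Sigma'=\Sigma(M)$. For $h\in L^\infty(\Sigma')$ we obtain $C(f,h)=C(fh,\one)=0$, that is,
\begin{equation}\label{half}
\int f\,Ph=\int h\,\ol{P\ol f},\qquad f\in L^\infty,\ h\in L^\infty(\Sigma').
\end{equation}
Write $\E'=\E(\cdot\,|\,\Sigma')$. All functions in $M$ are $\Sigma'$-measurable, so the left side of \eqref{half} is unchanged when $f$ is replaced by $\E'f$. Comparing the right sides gives $P=P\E'$ on $L^\infty$. Thus $\beta(f,h)=\beta(\E'f,\E'h)$ for all $f,h\in L^\infty$, and consequently $C(f,h)=C(\E'f,\E'h)=0$.
\end{proof}

\subsection{Elimination of the Weights}

Fix a generic $g$. For $\lambda\in\Lambda\cup\{0\}$ put $x_\lambda=\one-\lambda g$. Let $v_\lambda$ be its norming weight, so that $v_0=\one$, and let $w_\lambda$ be a strictly positive admissible weight for it. We have no formula for $v_\lambda$. The next lemma shows that it can nevertheless be moved across $P$.

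\begin{lemma}\label{move}
Let $D_1,D_2\subseteq\C$ be disjoint Borel sets, and let $f,h\in L^\infty$ be supported in $g^{-1}(D_1)$ and $g^{-1}(D_2)$, respectively. Then for every $\lambda\in\Lambda$ and every bounded Borel function $\phi$,
$$\beta\big(\phi(v_\lambda)f,h\big)=\beta\big(f,\phi(v_\lambda)h\big).$$
\end{lemma}

\begin{proof}
For each $\lambda\in\Lambda\cup\{0\}$ choose distinct points $\lambda_n\in\Lambda$ tending to $\lambda$. By Lemma \ref{limit} and the regularity of $x_\lambda$, we can fix convex combinations such that, almost everywhere,
\begin{equation}\label{conv}
v_\lambda=\lim_jv'_{\lambda,j},\qquad v'_{\lambda,j}\in{\rm conv}\{v_{\lambda_n}:n\ge j\}.
\end{equation}
The countably many functions $g,v_\lambda,w_\lambda$ define a measurable map $\Psi$ from $\Omega$ to the Polish space $\C^{\mathbb N}$. We denote the coordinate functions on $\C^{\mathbb N}$ by the same letters. There is a Borel set $G\subseteq\C^{\mathbb N}$ of full $\Psi_*\mu$-measure at every point of which $v_0=1$, $v_\lambda\ge0$, $w_\lambda>0$, $1-\lambda g\ne0$ and \eqref{conv} hold for all $\lambda$.

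For Borel sets $K_1,K_2\subseteq G$, let $\nu(K_1,K_2)$ be the supremum of $|\beta(f,h)|+|\beta(h,f)|$ over real $f,h$ bounded by one and supported in $\Psi^{-1}(K_1)$ and $\Psi^{-1}(K_2)$, respectively.

\smallskip
\noindent\emph{Claim. If $K_1,K_2\subseteq G$ are compact, $g(K_1)\cap g(K_2)=\emptyset$ and $\nu(K_1,K_2)>0$, then there are $s_i\in K_i$ with $v_\lambda(s_1)=v_\lambda(s_2)$ for all $\lambda\in\Lambda$.}
\smallskip

The function $\nu$ is finitely subadditive in each variable. By repeatedly taking finite covers, we find decreasing compact sets $K_i^n\subseteq K_i$ whose diameters tend to zero, with $\nu_n=\nu(K_1^n,K_2^n)>0$. They shrink to points $s_i\in K_i$. Choose real $f_n,h_n$ that attain at least half of the supremum $\nu_n$. Along a subsequence,
$$\beta(f_n,h_n)/\nu_n\to p,\qquad\beta(h_n,f_n)/\nu_n\to\ol q,\qquad (p,q)\ne(0,0).$$
If $a,b$ are continuous on $\C^{\mathbb N}$, then their oscillations on the sets $K_i^n$ tend to zero. By the definition of $\nu_n$, it follows that
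$$\frac{\beta(af_n,bh_n)}{\nu_n}\to a(s_1)b(s_2)\,p,\qquad\frac{\beta(ah_n,bf_n)}{\nu_n}\to a(s_2)b(s_1)\,\ol q,$$
where $a,b$ are composed with $\Psi$ inside $\beta$. Insert $f_n,h_n$ in \eqref{adm} for $x_\lambda$, divide by $\nu_n$, and pass to the limit. With $z_i=g(s_i)$ and $\zeta_\lambda=\ol{(1-\lambda z_1)}(1-\lambda z_2)$, we get
\begin{align}
w_\lambda(s_1)\re(p\zeta_\lambda)&=w_\lambda(s_2)\re(q\zeta_\lambda),\label{scalarw}\\
v_\lambda(s_1)\re(p\zeta_\lambda)&=v_\lambda(s_2)\re(q\zeta_\lambda).\label{scalarv}
\end{align}

Since $z_1\ne z_2$, the map $m(\lambda)=(1-\lambda z_2)/(1-\lambda z_1)$ is a M\"obius transformation, and $\zeta_\lambda$ is a positive multiple of $m(\lambda)$. So the numbers $\zeta_\lambda/|\zeta_\lambda|$, $\lambda\in\Lambda$, are dense in the unit circle. By \eqref{scalarw}, the real linear forms $\re(p\zeta)$ and $\re(q\zeta)$ have the same sign, or vanish together, on a dense set of directions. Hence $p\ne0$ and $q=\kappa p$ for some $\kappa>0$.

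The equation $\re(p\,m(\lambda))=0$ defines a circle or a line, so it has at most three solutions in $\Lambda$. By \eqref{scalarv},
$$v_\lambda(s_1)=\kappa\,v_\lambda(s_2)$$
for all but at most three $\lambda\in\Lambda$. By \eqref{conv}, this equality then holds for every $\lambda\in\Lambda\cup\{0\}$. Taking $\lambda=0$ gives $\kappa=1$, which proves the claim.

\smallskip
Now fix $\lambda\in\Lambda$ and disjoint Borel sets $I_1,I_2\subseteq\R$. By the claim, $\nu(K_1,K_2)=0$ for all compact sets $K_i\subseteq G\cap\{g\in D_i,\ v_\lambda\in I_i\}$. The inner regularity of $\Psi_*\mu$ and the separate continuity of $\beta$ give
$$\beta\big(\chi_{I_1}(v_\lambda)f,\chi_{I_2}(v_\lambda)h\big)=0$$
for $f,h$ as in the statement. Applying this to a Borel set and its complement, in both orders, proves the lemma when $\phi$ is an indicator. The general case follows by uniform approximation.
\end{proof}

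\begin{proof}[Proof of Lemma \ref{local}]
Let $D_1,D_2$ be disjoint closed discs and put $A_i=g^{-1}(D_i)$. Fix $\lambda\in\Lambda$ and write $x=x_\lambda$, $v=v_\lambda$. Let $f,h\in L^\infty_\R$ be supported in subsets of $A_1$ and $A_2$ on which $v$ is bounded. By \eqref{adm} and Lemma \ref{move},
$$\re\beta(fv\ol x,hx)=\re\beta(hv\ol x,fx)=\re\beta(h\ol x,fvx).$$
This says that $C(fv\ol x,hx)$ is real. By \eqref{Creal},
$$C(fv\ol x,hx)=C(fvx,h\ol x),$$
and this identity extends to complex $f,h$ by bilinearity. Replace $f$ by $f/(v\ol x)$ and $h$ by $h/\ol x$, first on sets where these are bounded, and then pass to the limit. With $\sigma_\lambda=x/\ol x=\sgn(\one-\lambda g)^2$, we obtain
\begin{equation}\label{sign}
C(f,\sigma_\lambda h)=C(\sigma_\lambda f,h)
\end{equation}
for all $f,h\in L^\infty$ supported in $A_1\cap\{v_\lambda>0\}$ and $A_2$, respectively. By iteration, \eqref{sign} holds for all integer powers of the unimodular function $\sigma_\lambda$, and hence for all continuous functions of it.

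Choose a unimodular $\zeta$ such that $\im(\zeta z_1)<\im(\zeta z_2)$ for all $z_i\in D_i$. Choose $\lambda_n\in\Lambda$ with $\lambda_n\to0$ and $\lambda_n/|\lambda_n|\to\zeta$. On $D_1\cup D_2$ we have
$$\arg(1-\lambda z)=-\im(\lambda z)+O(|\lambda|^2).$$
So for large $n$, the map $z\mapsto\sgn(1-\lambda_nz)^2$ sends $D_1$ and $D_2$ to disjoint compact sets. Take a continuous function equal to one on the first set and to zero on the second. It shows that $C(f,h)=0$ whenever $f$ is supported in $A_1\cap\{v_{\lambda_n}>0\}$ and $h$ in $A_2$. By Lemma \ref{limit} and $v_0=\one$, the sets $\{v_{\lambda_n}>0\}$ with $n$ large cover $\Omega$. Therefore $C(f,h)=0$ for all $f,h$ supported in $g^{-1}(D_1)$ and $g^{-1}(D_2)$.

By finite covers, the same holds for disjoint compact sets $D_1,D_2$. By inner regularity, it holds for disjoint Borel sets. Applying it to a Borel set and its complement gives \eqref{module}.
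\end{proof}

\section{Contractive Projections on Function Spaces}

We return to an arbitrary nondegenerate contractive projection $P$ and prove Theorem \ref{main} in three steps.

\subsection{Step I: Extension to a Hilbert Space}

\begin{proposition}\label{hilbert}
There are $x_0\in M$ of full support and $w>0$, with $w\ol{x_0}\in N$, such that
\begin{equation}\label{global}
P^*(w\ol f)=w\,\ol{Pf},\qquad f\in x_0L^\infty .
\end{equation}
Moreover, there is an orthogonal projection $\widehat P$ on $\HH=L^2(w\,d\mu)$ that agrees with $P$ on $X\cap\HH$.
\end{proposition}

\begin{proof}
Let $B\in\Sigma_P$ be non-null. Apply Lemmas \ref{residual} and \ref{zero} and Theorem \ref{sym} on $\chi_BX$. They give a non-null subset $S\in\Sigma_P$ of $B$ and functions $x\in M$, $v\ge0$, both with support $S$, such that $v\ol x\in N$, $\|x\|=\|v\ol x\|=1$, and $P^*(v\ol f)=v\ol{Pf}$ for $f\in xL^\infty$. Take a maximal family $(S_n,x_n,v_n)_{n\geq1}$ of such triples with the $S_n$ disjoint. These sets cover $\Omega$. Put $x_0=\sum2^{-n}x_n$ and $w=\sum v_n$. Then $w\ol{x_0}\in N$, and \eqref{global} holds on each $S_n$, hence on $\Omega$.

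For $f\in x_0L^\infty$, \eqref{global} gives
$$\int|Pf|^2w=\int Pf\cdot P^*(w\ol f)=\int Pf\cdot\ol fw .$$
Thus $P$ extends from $x_0L^\infty$ to a contraction $\widehat P$ on $\HH$ with $(\widehat Pf,\widehat Pf)_\HH=(\widehat Pf,f)_\HH$. Such an operator is an orthogonal projection. If $f\in X\cap\HH$, then $f\chi_{\{|f|\le n|x_0|\}}\to f$ in both spaces, so $\widehat Pf=Pf$.
\end{proof}

Since $X\cap\HH$ is dense in both spaces, $\Sigma_P$ consists exactly of the sets whose indicators commute with $\widehat P$. Also, $M\cap\HH$ is dense in $M$ and in $\Ran\widehat P$.

\subsection{Step II: The Norm on the Range}

\begin{lemma}\label{rho}
Every $x\in M$ of full support has a norming weight of the form $\rho w$, where $\rho$ is $\Sigma_P$-measurable.
\end{lemma}

\begin{proof}
By Lemmas \ref{residual} and \ref{limit}, we may assume that $x$ is regular. Write its norming weight as $\rho w$, and put $K=\{|x_0|\le n|x|,\ \rho\le n\}$. For $f,h\in\chi_Kx_0L^\infty$, Theorem \ref{sym} gives
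$$(\widehat Pf,\rho h)_\HH=(\rho f,\widehat Ph)_\HH .$$
So $\chi_K\widehat P\chi_K$ commutes with the bounded self-adjoint operator $\rho\chi_K$. By the spectral theorem, it commutes with $\chi_{\{\rho\le t\}}$ for every $t$. As $n\to\infty$, the sets $K$ increase to $\Omega$, so $\widehat P$ commutes with $\chi_{\{\rho\le t\}}$. Hence $\{\rho\le t\}\in\Sigma_P$.
\end{proof}

For $x\in\HH$ we write $[x]=\la x,x\ra^{1/2}$.

\begin{proof}[Proof of Theorem \ref{main}(2)]
Suppose first that $x,y\in M\cap\HH$ have full support and that $[x]=[y]$. Multiplying $y$ by a unimodular $\Sigma_P$-measurable function, we may assume that $\re\la y,x\ra=0$. The path
$$\gamma(t)=x\cos t+y\sin t,\qquad 0\le t\le\pi/2,$$
then satisfies $\re\la\gamma'(t),\gamma(t)\ra=0$. For almost every $t$, the function $\gamma(t)$ has full support and the Lipschitz function $\|\gamma(\cdot)\|$ is differentiable at $t$. For such $t$, let $\rho w$ be a norming weight for $\gamma(t)$ as in Lemma \ref{rho}. Then
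$$\frac d{dt}\|\gamma(t)\|=\re\int\gamma'(t)\ol{\gamma(t)}\rho w=\lim_{n\to\infty}\int_{\{\rho\le n\}}\rho\,\re\la\gamma'(t),\gamma(t)\ra=0 .$$
Hence $\|x\|=\|y\|$.

Now suppose only that $[y]\le[x]$. Let $\varepsilon\to0$ along a sequence for which $x_\varepsilon=x+\varepsilon x_0$ and $y_\varepsilon=y+\varepsilon x_0$ have full support. Put $m_\varepsilon=\min([x_\varepsilon],[y_\varepsilon])$. By the first case,
$$\Big\|\frac{m_\varepsilon}{[y_\varepsilon]}y_\varepsilon\Big\|=\Big\|\frac{m_\varepsilon}{[x_\varepsilon]}x_\varepsilon\Big\|\le\|x_\varepsilon\| .$$
The factor $m_\varepsilon/[y_\varepsilon]$ is at most one, and it tends to one on $\{[y]>0\}$, which contains the support of $y$. Order continuity gives $\|y\|\le\|x\|$.
\end{proof}

\subsection{Step III: The Lattice Structure}

\begin{proof}[Proof of Theorem \ref{main}(1) and (3)]
The space $M_0=P(x_0L^\infty)$ is an $L^\infty(\Sigma_P)$-module. It is contained in $\HH$ and dense in $M$, and by \eqref{global} we have $w\ol u\in N$ for $u\in M_0$. Choose a dense sequence $(f_n)$ in $M_0$ with $f_1=x_0$. Define inductively
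$$c_{nk}=\frac{\la f_n,u_k\ra}{[u_k]^2}\quad(k<n),\qquad u_n=\frac{f_n-\sum_{k<n}c_{nk}u_k}{1+\sum_{k<n}|c_{nk}|}.$$
Then $u_1=x_0$, $u_n\in M_0$, and $\la u_n,u_m\ra=0$ for $n\ne m$.

Let $L$ be the space of finite sums $\sum h_nu_n$, where $h_n\in L^\infty(\Sigma_P)$ is supported in $\{[u_n]>0\}$. It contains $f_n\chi_{\{\sum_k|c_{nk}|\le j\}}$ for all $n$ and $j$, so it is dense in $M$. We have
$$\Big[\sum h_nu_n\Big]^2=\sum|h_n|^2[u_n]^2 .$$
In particular the coefficients $h_n$ are unique, and $L$ is a complex vector lattice with modulus $\sum h_nu_n\mapsto\sum|h_n|u_n$. By part (2), the norm of $M$ is a lattice norm on $L$. An increasing order bounded sequence in $L$ involves only finitely many indices, and it converges by the order continuity of $X$. Lemma \ref{completion} now gives (3).

Since $w\ol{u_n}\in N$, the map $f\mapsto\la f,u_n\ra$ is continuous from $X$ to $L^1$. Since $\chi_Bw\ol{u_n}\in N$ for all $B\in\Sigma_P$, we also have $\la f,u_n\ra=\la Pf,u_n\ra$. Let $R_m$ be the $m$-th partial sum of the series in (1). It is continuous from $X$ to the topology of convergence in measure, and $R_m=R_mP$. On $L$ it deletes the coefficients with $n>m$, so it is a contraction there. Hence $R_m$ maps $M$ contractively into $M$, and $R_m\to I$ strongly on $M$. This proves (1).
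\end{proof}

\begin{proof}[Proof of Corollary \ref{lattice}]
Suppose that $X$ is order continuous. Replace it by the closed sublattice generated by $M$, which is separable, order continuous, and invariant under the projection $P$. Represent this sublattice as a function space, and apply Lemma \ref{nondeg} and Theorem \ref{main}.

Suppose instead that $M$ contains no copy of $c_0$. We use the renorming of T.~Figiel, W.~B.~Johnson and L.~Tzafriri \cite{FJT}:
$$\|f\|_0=\sup\{\|Pz\|:|z|\le|f|\}.$$
By the Riesz decomposition property this is a lattice seminorm, and $\|Pf\|\le\|f\|_0\le\|f\|$. So $M$ is isometric to a 1-complemented subspace of the completion $X_0$ of $(X,\|\cdot\|_0)$.

Suppose that a sequence $0\le y_1\le y_2\le\dots\le y$ is not $\|\cdot\|_0$-Cauchy. Then there are $\delta>0$, indices $n_1<n_2<\cdots$ and elements $z_k$ with $|z_k|\le y_{n_{k+1}}-y_{n_k}$ and $\|Pz_k\|\ge\delta$. All finite sums $\sum\theta_kPz_k$ with $|\theta_k|\le1$ have norm at most $\|y\|$. By the Bessaga--Pe{\l}czy\'nski theorem, $M$ contains $c_0$, a contradiction. So $X_0$ is order continuous by Lemma \ref{completion}, and the first case applies.
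\end{proof}

\begin{proof}[Proof of Corollary \ref{lust}]
It is classical that Banach lattices have local unconditional constant one; see \cite{FJT}. For the converse, let $U$ be an ultraproduct of the spaces through which the inclusions factor. It is a complex Banach lattice. The factorizations give contractions $A:M\to U$ and, by taking weak limits in the reflexive space $M$, $B:U\to M$, with $BA=I$. Corollary \ref{lattice} applies to the range of $AB$.
\end{proof}

The following classical space shows that the hypotheses of Corollary \ref{lattice} cannot simply be dropped.

\medskip
\noindent{\bf Example.} Let $S^3$ be the unit sphere of $\C^2$, and let $M$ consist of the $f\in C(S^3)$ with $f(\zeta z)=\zeta f(z)$ for $|\zeta|=1$. Averaging over the circle shows that $M$ is 1-complemented in $C(S^3)$. The extreme points of its dual ball are the evaluations $\delta_z$, and any two nonproportional ones are at distance $2$.

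Suppose that $M$ were isometric to a Banach lattice. For a band projection $E$ of $M^*$, the isometries $e^{itE}$ depend continuously on $t$, so they preserve each line $\C\delta_z$. Thus $E\delta_z\in\{0,\delta_z\}$ for every $E$, and $\delta_z$ is a multiple of an atom. The closed set $\{z:\delta_z\ge0\}$ would then meet every circle $\{\zeta z:|\zeta|=1\}$ exactly once. This is impossible, because the Hopf fibration has no continuous section.

\section{The Douglas--And\^o Property}

We keep the notation of Section 4. The next lemma shows that each additional term in Theorem \ref{main} produces a Euclidean subspace.

\begin{lemma}\label{euclid}
Let $P$ be nondegenerate, let $A\in\Sigma_P$ be non-null, and let $a_1,\dots,a_k\in M\cap\HH$ satisfy $\la a_i,a_j\ra=\delta_{ij}\chi_A$. Then their span is Euclidean and 1-complemented in $X$.
\end{lemma}

\begin{proof}
By Theorem \ref{main}(2), $\|\sum c_ia_i\|=(\sum|c_i|^2)^{1/2}\|a_1\|$. Let $a^*\in N$ be a norming functional of norm one for $a_1$. Then $d\tau=a_1a^*d\mu$ is a positive measure on $A$ of mass $\|a_1\|$.

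For $y\in M\cap\HH$, put $r=(\sum_i|\la y,a_i\ra|^2)^{1/2}$. Bessel's inequality gives $r\le[y]$, so
$$\int\min(r,n)\,d\tau\le\|\min(r,n)a_1\|\le\|y\|$$
for all $n$. Hence the operator
$$Qy=\frac1{\|a_1\|}\sum_i\Big(\int\la y,a_i\ra\,d\tau\Big)a_i$$
satisfies $\|Qy\|\le\int r\,d\tau\le\|y\|$. It fixes each $a_i$ and extends to $M$, so $QP$ is the required projection.
\end{proof}

\begin{proof}[Proof of Theorem \ref{DA}]
The range of a weighted conditional expectation consists of the functions $hu\in X$ with $h$ measurable for $\Sigma'$. If this range is two-dimensional, it is spanned by $\chi_Bu$ and $\chi_{\Omega\setminus B}u$ for some $B\in\Sigma'$. This proves necessity.

For sufficiency, let $P$ be a contractive projection. By Lemma \ref{nondeg} and strict monotonicity, the support of $M$ is contained in that of $N$. So after restricting to the support of $M$, we may assume that $P$ is nondegenerate. We show that $u_n=0$ for all $n\ge2$; recall that $u_1$ has full support.

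Suppose not, say $u_2\ne0$. Choose a non-null $A\in\Sigma_P$ on which $[u_1]$ and $[u_2]$ are bounded away from zero, and put $a_i=\chi_Au_i/[u_i]$. By Lemma \ref{euclid} and the hypothesis, $H={\rm span}(a_1,a_2)$ is spanned by two disjoint functions. As $a_1$ has support $A$, there is $B\subseteq A$ with
$$H={\rm span}(\chi_Ba_1,\chi_{A\setminus B}a_1).$$

We claim that $\chi_Au_n=0$ for $n\ge3$. Otherwise, after shrinking $A$, we obtain a third function $a_3$ as in Lemma \ref{euclid}. Every two-dimensional subspace of ${\rm span}(a_1,a_2,a_3)$ is Euclidean and 1-complemented. So $a_2/a_1$, $a_3/a_1$ and all their linear combinations take at most two values on $A$. A generic combination separates the values of the pair $(a_2/a_1,a_3/a_1)$, so this pair takes at most two values. Then $a_1,a_2,a_3$ are linearly dependent, a contradiction.

By the claim, $\chi_AM$ is the closed span of $L^\infty(\Sigma_P)H$, and hence $\chi_BM\subseteq M$. So $\Ran\widehat P$ is invariant under the self-adjoint operator $\chi_B$, which gives $B\in\Sigma_P$. But then $a_2=ha_1$ with $h\in L^\infty(\Sigma_P)$, and $h\chi_A=\la a_2,a_1\ra=0$. This contradicts $a_2\ne0$.
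\end{proof}

\begin{proof}[Proof of Corollary \ref{examples}]
These spaces are separable and strictly monotone. We use Lebesgue measure for the duality. Let $H$ be a 1-complemented Euclidean subspace of dimension two. Composing its inner product with the projection gives a conjugate-linear isometry $J:H\to X^*$ such that $Jx$ norms $x$.

Fix representatives of a basis of $H$ and of its image under $J$. Then $x\mapsto x(\omega)$ and $x\mapsto\ol{Jx(\omega)}$ are linear forms on $H$. For almost every $\omega$, \eqref{phase} and continuity give $x(\omega)Jx(\omega)\ge0$ for all $x\in H$. Where the first form is nonzero, the second is therefore a multiple of it. Thus, on the support of $H$,
\begin{equation}\label{linear}
Jx=W\ol x\qquad(x\in H)
\end{equation}
for a function $W$ that does not depend on $x$. For a unit vector $x$, we can compute $Jx$ on $\{x\ne0\}$ by differentiating $\|(1+\varepsilon f)x\|$ at $\varepsilon=0$, for real bounded $f$. By continuity in $x$, the exceptional null sets below can be chosen independent of $x$.

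(1) For almost every $(s,t)$ in the support of $H$, \eqref{linear} reads
$$|x(s,t)|^{q-2}\,\|x(s,\cdot)\|_q^{p-q}=W(s,t)$$
for all unit vectors $x\in H$ with $x(s,t)\ne0$. Let $x$ tend to a unit vector $y$ with $y(s,t)=0$. If $\|y(s,\cdot)\|_q\ne0$, the left side tends to $0$ or $\infty$, because $q\ne2$. If $\|y(s,\cdot)\|_q=0$, the left side is a positive constant times $|x(s,t)|^{p-2}$, so it again tends to $0$ or $\infty$. Both are impossible. Hence no such $H$ exists, and Theorem \ref{DA} applies.

(2) Put $\psi(t)=\Phi'(t)/t$ and $c(x)=\int_I|x|\Phi'(|x|)$. For almost every $\omega$ in the support of $H$, \eqref{linear} reads
$$\psi(|x(\omega)|)=c(x)W(\omega)$$
for all unit vectors $x\in H$ with $x(\omega)\ne0$. Regard $c$ as a continuous function on the projective line of $H$, which is a round two-sphere. The identity shows that $c$ is invariant under rotations about the axis determined by the form $x\mapsto x(\omega)$.

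If $H$ is not spanned by two disjoint functions, then at least three pairwise nonproportional forms occur, and hence at least two distinct axes. Rotations about two distinct axes generate all rotations, so $c$ is constant. Then $\psi$ is constant on some interval $(0,r]$, contrary to the assumption. Theorem \ref{DA} therefore applies.

Conversely, let $I=(0,\infty)$ and let $\Phi$ be a multiple of $t^2$ on $[0,r]$. The indicators of three disjoint sets of equal and sufficiently large finite measure span a Euclidean space, which is 1-complemented by averaging. Its subspace of functions with integral zero is two-dimensional and 1-complemented, and it is not spanned by disjoint functions.
\end{proof}

\end{document}
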